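\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\vep}{\varepsilon}
\newcommand{\cn}{\Omega}
\newcommand{\prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\Bi}{\operatorname{Bi}}
\newcommand{\Cmax}{\mathcal C_{\max}}
\newcommand{\Cj}[1]{\mathcal C_{(#1)}}
\newcommand{\op}{o_{\mathrm p}}
\newcommand{\whp}{\textbf{whp}}
\newcommand{\NV}{\overline N}
\newcommand{\one}{\mathbf 1}
\newcommand{\nc}{\nleftrightarrow}

\begin{document}

\title[Random subgraphs of Hamming graphs]{Random subgraphs of Hamming graphs:\\ Gaussian fluctuations and duality\\ in the supercritical phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
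We consider bond percolation on the Hamming graph $H(d,n)$, which has $V=n^d$ vertices and degree $\cn=d(n-1)$. The volume may tend to infinity in any way, so both fixed $d$ and the hypercube are included. Let $p=p_c+\vep/\cn$ with $V^{-1/3}\ll\vep\ll1$. The largest component is known to have about $2\vep V$ vertices.

We prove that, throughout this range, its size is asymptotically normal with variance $(2+o(1))V/\vep$, and that the second largest component has size $(2+\op(1))\vep^{-2}\log(\vep^3V)$. The latter is also the size of the largest component at $p_c-\vep/\cn$. This establishes the duality conjectured by van der Hofstad and Luczak for $H(2,n)$, and left open by van der Hofstad and Nachmias for the hypercube.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the component structure of random subgraphs of the Hamming graph $H(d,n)$. The vertices of $H(d,n)$ are the words of length $d$ over an alphabet of $n$ letters, and two words are adjacent when they disagree in a single position. There are $V=n^d$ vertices, each of degree $\cn=d(n-1)$, and $\log V\le\cn$. We allow all $d,n\ge2$, and let $V\to\infty$ (equivalently, $\cn\to\infty$) in an arbitrary way. The case $n=2$ is the hypercube.

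Under $\prob_p$, the edges are independently \emph{open} with probability $p$. Let $C(v)$ be the \emph{cluster}, or open component, of a vertex $v$, and put $\chi(p)=\E_p|C(v)|$. Let $\Cmax=\Cj1,\Cj2,\dots$ be the clusters in decreasing order of size. Following Borgs, Chayes, van der Hofstad, Slade and Spencer \cite{bchss1,bchss2}, define $p_c$ by
\[
\chi(p_c)=\lambda V^{1/3},
\]
where $\lambda>0$ is a sufficiently small constant. Those papers show that $|\Cmax|$ is of order $V^{2/3}$ in the \emph{critical window} $p=p_c+O(V^{-1/3}/\cn)$.

Above the window, write $p=p_c+\vep/\cn$. Van der Hofstad and Luczak \cite{hl} proved the law of large numbers
\begin{equation}\label{LLN}
|\Cmax|=2\vep V(1+\op(1))
\end{equation}
for $d=2$ and $(\log V)^{1/3}V^{-1/3}\ll\vep\ll1$. They conjectured that
\begin{equation}\label{dual}
|\Cj2|=2\vep^{-2}\log(\vep^3V)(1+\op(1)),
\end{equation}
as for the Erd\H os--R\'enyi random graph \cite{Bol,Luc}. With Spencer \cite{hls}, they obtained the upper bound $2^8\vep^{-2}\log(\vep^3V)$ under the same restrictions on $d$ and $\vep$. Nachmias \cite{Nach} located the window without the logarithmic loss for $d=2,3$. Van der Hofstad and Nachmias \cite{HN} then proved \eqref{LLN} for all $V^{-1/3}\ll\vep\ll1$, both for every fixed $d$ and for the hypercube. They showed that $|\Cj2|=\op(\vep V)$, and left \eqref{dual} open. Earlier results on the hypercube \cite{AKS,BKL}, and results for general regular graphs such as \cite{DK}, apply much further from the window.

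Below the window, at $p=p_c-\vep/\cn$, the right side of \eqref{dual} is an upper bound on $|\Cmax|$ \cite{bchss1}. Hulshof and Nachmias \cite{HuN} proved a lower bound of the same order, and conjectured that the constant is $2$. Both duality questions are recorded as open in \cite{BBN}, which finds the scaling limit of the hypercube inside the window.

Our aim is to sharpen \eqref{LLN} to a central limit theorem and to prove \eqref{dual}, for all Hamming graphs and all the way down to the window. Limits are taken as $V\to\infty$. We write \whp{} for ``with probability tending to $1$'', $\op(1)$ for a quantity tending to $0$ in probability, and $a\ll b$ for $a=o(b)$. Inequalities are asserted for large $V$, and error terms are uniform over the vertices and sets involved. The letter $C$, without an argument, denotes a constant that may vary between occurrences. We write $\E[X;\mathcal A]$ for the expectation of $X$ on the event $\mathcal A$, and drop the subscript $p$ when it is clear.

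\subsection{The model and the main results}

Throughout the paper,
\[
V^{-1/3}\ll\vep\ll1,\qquad L=\vep^3V,
\]
so that $L\to\infty$.

\begin{theorem}[The supercritical phase for $H(d,n)$]\label{thm-main}
Let $p=p_c+\vep/\cn$.
\begin{enumerate}
\item[(a)] We have $\E|\Cmax|=(2+o(1))\vep V$ and $\var|\Cmax|=(2+o(1))V/\vep$, and
\[
\frac{|\Cmax|-\E|\Cmax|}{\sqrt{2V/\vep}}
\]
converges in distribution to a standard normal random variable.
\item[(b)] For every fixed $j\ge2$, we have $|\Cj j|=2\vep^{-2}\log(\vep^3V)(1+\op(1))$.
\end{enumerate}
\end{theorem}

\begin{theorem}[The dual subcritical phase]\label{thm-sub}
Let $p=p_c-\vep/\cn$. For every fixed $j\ge1$, we have $|\Cj j|=2\vep^{-2}\log(\vep^3V)(1+\op(1))$.
\end{theorem}

The condition $\vep\gg V^{-1/3}$ cannot be weakened, since inside the window $|\Cmax|$ is of order $V^{2/3}$. For the complete graph, the analogue of Theorem~\ref{thm-main}(a) is due to Pittel and Wormald \cite{PW}; see also \cite{BR}. The percolation estimates that we take from the literature concern only $p\le p_c$, and are listed in Section~\ref{sec-known}. In particular, we do not assume \eqref{LLN}.

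\subsection{Discussion and heuristics}

The following picture, which is not used in the proofs, explains the constants. When a cluster is explored vertex by vertex, the number of active vertices should behave like a random walk with unit variance and drift $\vep-t/V$ at time $t$. A walk that survives returns to zero near time $2\vep V$. There its slope is $-\vep$ and its variance is $2\vep V$, so the return time has variance $2V/\vep$. An early return at time $k$ has cost $e^{-\vep^2k/2}$, which leads to \eqref{dual}.

The difficulty is that $\cn p_c-1$ is in general of order $1/\cn$ \cite{FHHH}, which can be far larger than $\vep$. A comparison with a $\Bi(\cn,p)$ branching process, as in \cite{hl,hls}, then cannot detect the drift. We instead take whole clusters at a slightly subcritical $p_0$ as the individuals of the branching process, so that the short-range corrections are absorbed into $\chi(p_0)$. Joining slightly subcritical clusters by sprinkled edges is also the starting point of \cite{BBN}. The main new estimate is that the explored set is uniformly sparse as seen from \emph{every} vertex. It replaces the bound on the number of vertices per line in \cite{hl}.

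For the central limit theorem we do not follow the walk to its return. The Cauchy--Schwarz argument of O'Donnell and Servedio \cite{OS} bounds the variance from below in terms of a derivative in $p$. We show that this bound is asymptotically an equality, and this forces $|\Cmax|$ to be close to a linear function of a binomial random variable.

We also use the external field of \cite{AB}, a change of measure of the kind found in \cite{DM}, and, for large $d$, sprinkling arguments modelled on \cite{AKS,Bol,BKL,DK}. We do not treat fixed $\vep>0$, give a formula for $\E|\Cmax|$ to the precision of the fluctuations, or identify the fluctuations of $|\Cj2|$.

\section{Overview of the proof of Theorem \ref{thm-main}}

In this section we state four propositions and deduce both theorems from them. Put
\[
N=\vep^{-2}(\log L)^2,
\]
so that $N\ll\vep V$. Call a set of vertices \emph{small} if it has at most $N$ elements, and \emph{large} otherwise. Let $Z$ be the number of vertices in large clusters.

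\begin{proposition}[The cluster tail]\label{prop-tail}
Let $p=p_c+\vep/\cn$. Then
\[
\prob(C(v)\text{ large})=(2+o(1))\vep,\qquad \E[|C(v)|;C(v)\text{ small}]=(1+o(1))/\vep.
\]
For fixed $0\le\beta<1/2$ and all $k\ge1$,
\begin{equation}\label{tail}
\E[|C(v)|;\,k\le|C(v)|\le N]\le C\vep^{-1}e^{-\beta\vep^2k}+V^{-49}.
\end{equation}
\end{proposition}

\begin{proposition}[Uniqueness of the large cluster]\label{prop-unique}
Let $p=p_c+\vep/\cn$. The probability that $Z\le3\vep V$ and there are at least two large clusters is $O(L^{-9})$.
\end{proposition}

\begin{proposition}[Binomial approximation]\label{prop-bin}
Let $p=p_c+\vep/\cn$. On an extended probability space there is a $\Bi(\lfloor2\vep\cn V\rfloor,p)$ random variable $\Xi$ such that
\[
\E\Big[\big(Z-\E Z-\vep^{-1}(\Xi-\E\Xi)\big)^2\Big]=o(V/\vep).
\]
\end{proposition}

\begin{proposition}[Many clusters of nearly maximal size]\label{prop-many}
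Let $p=p_c\pm\vep/\cn$, and fix $\gamma\in(0,1)$. Then \whp{} at least $\vep^{-2}L^{(1-\gamma)/2}$ vertices lie in small clusters of size at least $2\gamma\vep^{-2}\log L$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm-main}(a)]
Let $\sigma^2=2V/\vep$, so that $\vep^2V^2=L\sigma^2/2$. By Proposition~\ref{prop-tail}, $\E Z=(2+o(1))\vep V$. Since $\cn p\to1$ (see \eqref{pc} below), $\var\Xi=(1+o(1))\vep^2\sigma^2\to\infty$. By Proposition~\ref{prop-bin} and the central limit theorem for the binomial distribution, $(Z-\E Z)/\sigma$ converges to a standard normal variable, together with its second moment. Its square is therefore uniformly integrable.

Let $\mathcal E_1$ be the event in Proposition~\ref{prop-unique}, and let $\mathcal E_2=\{|Z-\E Z|\ge\vep V/2\}$. Both have probability $o(1)$. If neither occurs, then there is exactly one large cluster, and $|\Cmax|=Z$. In all cases $\big||\Cmax|-Z\big|\le Z+N$. This is at most $4\vep V$ on $\mathcal E_1$, and at most $7|Z-\E Z|$ on $\mathcal E_2$. Hence
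\[
\E\big[(|\Cmax|-Z)^2\big]\le16\vep^2V^2\,\prob(\mathcal E_1)+49\,\E\big[(Z-\E Z)^2;\mathcal E_2\big]=o(\sigma^2),
\]
and all three assertions pass from $Z$ to $|\Cmax|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}(b) and Theorem \ref{thm-sub}]
We have just seen that, in the supercritical case, \whp{} every cluster other than $\Cmax$ is small and $\Cmax$ is large. Let $k=2\gamma\vep^{-2}\log L$.

If $\gamma>1$, choose $\beta<1/2$ with $2\beta\gamma>1$. By \eqref{tail}, the expected number of small clusters of size at least $k$ is at most
\[
Vk^{-2}\big(C\vep^{-1}e^{-\beta\vep^2k}+V^{-49}\big)\le CL^{1-2\beta\gamma}+o(1)=o(1).
\]
In the subcritical case the same computation applies to all clusters, by \eqref{subtail} below.

If $\gamma<1$, then by Proposition~\ref{prop-many} there are \whp{} at least $\vep^{-2}L^{(1-\gamma)/2}/N$ small clusters of size at least $k$, and this number tends to infinity.
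\end{proof}

Section~\ref{S-sub} contains the estimates on subcritical clusters that we need. In Section~\ref{S-BP} we analyse the exploration process and prove Propositions~\ref{prop-tail} and~\ref{prop-unique}. Propositions~\ref{prop-bin} and~\ref{prop-many} are proved in Section~\ref{S-conc}.

\section{Subcritical clusters and sparse sets}\label{S-sub}

Let $D$ be the transition matrix of simple random walk on $H(d,n)$, and let $\tau_p(x,y)=\prob_p(x\leftrightarrow y)$. These symmetric matrices are convolutions on $\mathbb Z_n^d$, so they commute. The eigenvalues of $D$ are $1-nj/\cn$ for $0\le j\le d$, the top one being simple. Inequalities between matrices or functions are meant entrywise. For a function $f$ on the vertices, $\|f\|$ is the maximum norm, $\sum f$ is the sum of its values, and $\bar f=V^{-1}\sum f$. We write $x\sim y$ for adjacency, and $e(S,S')$ for the number of pairs $(x,y)\in S\times S'$ with $x\sim y$.

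\subsection{Known estimates}\label{sec-known}

The following hold for $p\le p_c$, with constants independent of $d$ and $n$:
\begin{gather}
\nabla_p:=\max_{x\sim y}(\tau_p^3)(x,y)\le C/\cn+10\chi(p)^3/V,\label{tri}\\
(1-\nabla_p)\cn\chi(p)^2\le\chi'(p)\le\cn\chi(p)^2,\label{AN}\\
\E_p|C(v)|^2\le\chi(p)^3,\qquad
\E_p\big[|C(v)|e^{t|C(v)|}\big]\le\frac{\chi(p)}{\sqrt{1-2t\chi(p)^2}}\quad(0\le2t<\chi(p)^{-2}),\label{TG}\\
\|\tau_pf\|_2\le Cd\,\|f\|_2\quad\text{whenever }\bar f=0.\label{IR}
\end{gather}
Here \eqref{tri} is the triangle condition \cite[Proposition 1.2 and Theorem 1.3]{bchss2}. The differential inequality \eqref{AN} and the tree-graph bounds \eqref{TG} are due to Aizenman and Newman \cite{AN}; see \cite{bchss1} for finite graphs. Finally, \eqref{IR} follows from the infrared bound \cite[Theorem 6.1]{bchss2}. That bound gives $0\le\hat\tau_p(k)\le C/(1-a_p\hat D(k))$ with $a_p\in[0,1]$, and $\hat D(k)\le1-1/d$ for $k\ne0$.

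We take $10\lambda^3\le1/4$. Integrating \eqref{AN} with the help of \eqref{tri} gives, for $p'\le p''\le p_c$,
\begin{equation}\label{int}
0\le\cn(p''-p')-\Big(\frac1{\chi(p')}-\frac1{\chi(p'')}\Big)\le\frac{C}{\cn\chi(p')}+\frac{10\chi(p'')^2}{V}.
\end{equation}
In particular, for an absolute constant $C_*$ and any $V^{-1/3}\ll\vep'\ll1$,
\begin{equation}\label{pc}
1-o(1)\le\cn p_c\le1+\frac{C_*}{\cn},\qquad
\vep'\chi\Big(p_c-\frac{\vep'}{\cn}\Big)=1+O\Big(\frac1\cn+\frac{V^{-1/3}}{\vep'}\Big).
\end{equation}
Together with \eqref{TG}, this shows that at $p=p_c-\vep/\cn$, for fixed $0\le\beta<1/2$,
\begin{equation}\label{subtail}
\E[|C(v)|;|C(v)|\ge k]\le C\vep^{-1}e^{-\beta\vep^2k}.
\end{equation}

\begin{lemma}[Edges touching a union of clusters]\label{lem-score}
Let $p\in(0,1)$. Let $W$ be a set of vertices, possibly random, that is independent of the edges and whose law does not depend on $p$. Let $\mathcal Z$ be the union of the clusters meeting $W$. Let $T$ be the number of edges with an end in $\mathcal Z$, and let $X$ be the number of these that are open, minus $pT$. Then $\E X=0$ and
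\[
\E X^2=p(1-p)\E T\le p\cn\,\E|\mathcal Z|,\qquad \E\big[X|\mathcal Z|\big]=p(1-p)\frac{d}{dp}\E|\mathcal Z|.
\]
\end{lemma}

\begin{proof}
Starting from $W$, reveal one at a time the edges that touch a vertex known to be in $\mathcal Z$. The outcomes, continued by independent ones after the last, form an i.i.d.\ Bernoulli sequence $(\omega_i)$. For this sequence $T$ is a stopping time and $X=\sum_{i\le T}(\omega_i-p)$, so Wald's identities apply. Differentiating the product measure gives the last identity with $X$ replaced by the centred sum over all edges, and the unrevealed edges contribute nothing.
\end{proof}

With $W=\{v\}$, the Cauchy--Schwarz inequality gives $(p(1-p)\chi'(p))^2\le p\cn\chi(p)\E|C(v)|^2$. By \eqref{tri}--\eqref{TG} and \eqref{pc}, it follows that
\begin{equation}\label{second}
\E_p|C(v)|^2=(1+o(1))\chi(p)^3\qquad\text{for }p=p_c-\vep'/\cn,\quad V^{-1/3}\ll\vep'\ll1.
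\end{equation}

\subsection{A maximum principle}

Put
\[
\mu=1+\frac{C_*+1}{\cn}+\vep,\qquad \nu=\mu\Big(1+\frac1{8d}\Big).
\]

\begin{lemma}[Maximum principle]\label{lem-max}
There is an absolute integer $A\ge1$ with the following property. If a function $f\ge0$ and a number $g\ge0$ satisfy $f\le\nu Df+g$, then
\[
\|f\|\le d^A\Big(g+\kappa\sum f\Big)
\]
in each of two situations: \textup{(a)} $\vep\le1/(8d)$ and $\kappa=1/V$; \textup{(b)} $d\to\infty$ and $\kappa=\cn^{-a}$ for a fixed $a>0$.
\end{lemma}

\begin{proof}
Let $P=\frac1n\mathrm{Id}+(1-\frac1n)D$. This chain picks a coordinate at random and resamples it uniformly. Since $\nu\ge1$, we have $f\le\nu Pf+g$, and hence $f\le\nu^tP^tf+t\nu^tg$. Suppose that $P^t\le\kappa'+R$, where $R\ge0$ has row sums at most $1/(2\nu^t)$. Then
\[
\|f\|\le2\nu^t\Big(tg+\kappa'\sum f\Big).
\]
It remains to find such a $t$, with $t\nu^t\le d^C$ and $\kappa'\le e\kappa$.

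(a) If $n-1\ge4(C_*+1)$, then $\nu\le e^{1/(2d)}$. Take $t=\lceil2d\log(2d)\rceil$ and $\kappa'=1/V$. The chain is uniform once every coordinate has been picked, and this fails with probability at most $de^{-t/d}\le1/(2\nu^t)$.

For the remaining, bounded, values of $n$ we have $\nu\le e^{C/d}$. Take $t=\lceil d\log\cn\rceil$ and $R=0$. If $I$ is the set of coordinates not yet picked, then
\[
VP^t\le\E n^{|I|}=\sum_{I'}(n-1)^{|I'|}\prob(I'\subseteq I)\le\big(1+(n-1)e^{-t/d}\big)^d\le e.
\]

(b) Take $t$ to be a large constant, so that $\nu^t\to1$. The $t$ chosen coordinates are \whp{} distinct, and each changes with probability at least $1/2$. So, with probability at least $3/4$, the distance $r$ travelled lies in $(a+1,t]$. Given $r$, the position is uniform on a sphere with $\binom dr(n-1)^r\ge(\cn/r)^r\ge\cn^a$ points.
\end{proof}

Put $A_1=2A+3$ and $J=4A+6$. Let $A_2$ be a large even integer, depending only on $A$. It suffices to prove our results along subsequences, so we may assume that one of the following cases holds.
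\begin{align*}
&\text{Case I:}\quad d^{2A+2}\vep\to0. &&\text{Put }\NV=\tfrac32\vep V,\quad\kappa=1/V.\\
&\text{Case II:}\quad \liminf d^{2A+2}\vep>0. &&\text{Put }\NV=\cn^{A_2},\quad\kappa=\cn^{-2A_2}.
\end{align*}
In Case II we have $d\to\infty$, $\vep\ge\cn^{-A_1}$ and $\cn=V^{o(1)}$, so $\NV\ll\vep V$. In both cases Lemma~\ref{lem-max} applies, $N\le\NV\le\frac32\vep V$, and $d^{2A}\kappa\NV\to0$.

\subsection{The two-point function on sparse sets}

Call a set $U$ of vertices \emph{$\delta$-sparse} if
\[
\|D\one_U\|\le\delta\qquad\text{and}\qquad d^A\|D^J\one_U\|\le\delta.
\]
In that case $\|D^j\one_U\|\le\delta$ for all $j\ge1$, and every subset of $U$ is $\delta$-sparse.

\begin{lemma}[Sparse sets look uniform]\label{lem-two}
Let $\delta\to0$. Uniformly over $p_0\le p_c$ with $\chi(p_0)\le1/\vep$, and over $2\delta$-sparse sets $U$ with $|U|\le2\NV$,
\[
\|D\tau_{p_0}\one_U\|\le\chi(p_0)\frac{|U|}{V}+o(1).
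\]
\end{lemma}

\begin{proof}
Let $p_1\le p_0$, and write $\tau_i=\tau_{p_i}$ and $\chi_i=\chi(p_i)$. Considering the first edge of an open path gives $\tau_1\le\mathrm{Id}+\cn p_1D\tau_1$. So, by Lemma~\ref{lem-max},
\begin{equation}\label{crude}
\|\tau_1f\|\le d^A\Big(\|f\|+\kappa\chi_1\sum f\Big)\qquad\text{for }f\ge0.
\end{equation}
Iterating the same inequality gives $D\tau_1\one_U\le C\sum_{j=1}^{J-1}D^j\one_U+C\tau_1D^J\one_U$. Hence
\begin{equation}\label{crude2}
\|D\tau_1\one_U\|\le C\delta+Cd^A\kappa\chi_1|U|.
\end{equation}
In Case II, the right side is $o(1)$ for $p_1=p_0$, provided $A_2>A+A_1$, and we are done. In Case I it is $o(1)$ whenever $\chi_1\le\vep^{-1/2}$. We may thus assume that Case I holds and $\chi_0>\vep^{-1/2}$. Choose $p_1$ with $\chi_1=\vep^{-1/2}$.

Couple the two percolations monotonically. If $y$ is in the $p_0$-cluster of $x$ but not in its $p_1$-cluster, then a $p_0$-open edge leaves the latter and is joined to $y$ outside it. Conditioning on the $p_1$-cluster gives
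\[
\tau_0\le\tau_1+\theta_1\tau_1D\tau_0,\qquad\text{where }\theta_1=\frac{\cn(p_0-p_1)}{1-p_1}.
\]
By \eqref{int}, $\theta_1\chi_1\le1+o(1)$.

Let $F=D\tau_0\one_U$ and $G=|F-\bar F|$. Then $\bar F=\chi_0|U|/V\le3$ and $\|G\|\le\|F\|$. By \eqref{IR} and the Cauchy--Schwarz inequality, $\bar G\le Cd(|U|/V)^{1/2}\le Cd\vep^{1/2}$. Since $F\le D\tau_1\one_U+\theta_1\tau_1D(\bar F+G)$, the bounds \eqref{crude} and \eqref{crude2} give
\[
\|F\|\le o(1)+\theta_1\chi_1\bar F+\theta_1d^A\big(\|F\|+\chi_1\bar G\big)
\le\bar F+o(1)+Cd^A\vep^{1/2}\|F\|+Cd^{A+1}\vep^{1/2}.
\]
The lemma follows, because $d^{A+1}\vep^{1/2}\to0$.
\end{proof}

\section{Comparisons to branching processes}\label{S-BP}

In this section $p=p_c+s\vep/\cn$, where $s\in\{1,-1\}$. Section~\ref{sec-explore} defines the exploration, and Section~\ref{sec-step} analyses a single step. The remaining subsections draw conclusions about small clusters, about large clusters, and about the lower bound on the tail.

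\subsection{Component exploration}\label{sec-explore}

Give the edges independent uniform labels in $[0,1]$, and call an edge $p'$-open if its label is at most $p'$. For a parameter $K\in[2,1/(10\vep)]$, put
\[
p_0=p_c-\frac{K\vep}{\cn},\qquad\chi_0=\chi(p_0),\qquad q=\frac{p-p_0}{1-p_0},\qquad\theta=\cn q.
\]
An edge that is not $p_0$-open is $p$-open with probability $q$. By \eqref{pc}, $\cn(p_0+q)=\cn p+p_0\theta\le\mu$.

Fix a set $S$ of \emph{forbidden} vertices, and a set $W$ of \emph{roots} disjoint from $S$. Assume that distinct roots are at distance greater than $2J$. Start with $U_0=W$, all of whose vertices are \emph{active}. Given $U_i$, pick an active vertex $y$ and proceed as follows.
\begin{enumerate}
\item Find the $p_0$-cluster $B$ of $y$ in the graph induced by $y$ and the vertices outside $U_i\cup S$.
\item Find the vertices outside $U_i\cup S\cup B$ that are joined to $B$ by a $p$-open edge. Let $\xi$ be their number. Declare them active, and declare $y$ inactive.
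\end{enumerate}
Let $U_{i+1}$ consist of $U_i$, $B$ and these $\xi$ vertices. If $Y_i$ is the number of active vertices, then
\[
|U_{i+1}|-|U_i|=|B|+\xi-1,\qquad Y_{i+1}-Y_i=\xi-1.
\]
The exploration ends when $Y_i=0$. At that time $U_i$ is the union of the $p$-clusters of the roots in the graph with $S$ deleted. For $W=\{v\}$ we denote this set by $C^S(v)$. Let $\mathcal F_i$ be the information revealed in the first $i$ steps. No edge of the graph in (1) has been examined in these steps.

\begin{lemma}[Explored sets are sparse]\label{lem-sparse}
There is a sequence $\delta\to0$, not depending on $K$, $S$ or $W$, such that, with probability at least $1-V^{-50}$, every $U_i$ with $|U_i|\le\NV$ is $\delta$-sparse.
\end{lemma}

\begin{proof}
Every entry of $D^j$ is at most $w_j$, where
\[
w_j=1/\cn\quad(1\le j<J),\qquad w_J=Cd^{-J/2}/(n-1).
\]
To see the second bound, consider a walk of $J$ steps from $x$ to $y$. The words $x$ and $y$ differ in at most $J$ coordinates, and every other coordinate is changed either never or at least twice. This allows $O(d^{J/2})$ of the $d^J$ sequences of coordinates. Given the sequence, the last step hits $y$ with probability at most $1/(n-1)$.

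Carry out the exploration by testing one edge at a time, always from a vertex $x$ already found to a vertex $z$ not yet found. A test succeeds, and $z$ is added, with conditional probability $p'=p_0$ or $p'=q$. Each ordered pair is tested at most once in each way. Let $f\ge0$, and let $U$ be the current set. Since $1+p'(e^{f(z)}-1)\le\exp(p'(e^{f(z)}-1))$, the process
\[
\exp\Big(\sum_{z\in U\setminus W}f(z)-\sum_{\text{tests so far}}p'\big(e^{f(z)}-1\big)\Big)
\]
is a supermartingale. So, with probability at least $1-V^{-52}$, at all times
\[
\sum_{z\in U\setminus W}f(z)\le\mu\sum_{x\in U}\big(D(e^f-1)\big)(x)+52\log V.
\]
Apply this to $f=a_jD^j(y,\cdot)/w_j$, for every vertex $y$ and every $1\le j\le J$, with numbers $a_j>0$ to be chosen. Here $e^f-1\le f\,(e^{a_j}-1)/a_j$, and $D^j\one_W\le w_j$ because the roots are far apart. Thus, with probability at least $1-V^{-50}$, at all times and for all $j\le J$,
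\begin{equation}\label{rec}
D^j\one_U\le\mu\,\frac{e^{a_j}-1}{a_j}\,D^{j+1}\one_U+w_j\Big(1+\frac{52\log V}{a_j}\Big).
\end{equation}

Take $a_J=1/(8d)$. Then Lemma~\ref{lem-max} applies to $D^J\one_U$, and for $|U|\le\NV$ it gives
\[
d^A\|D^J\one_U\|\le Cd^{2A+2-J/2}\,\frac{\log n}{n-1}+d^{2A}\kappa\NV=\frac{C\log n}{\cn}+o(1)=o(1).
\]
For $j<J$, since $\log V\le\cn$, inequality \eqref{rec} gives
\[
\|D^j\one_U\|\le2e^{a_j}\|D^{j+1}\one_U\|+\frac1\cn+\frac{52}{a_j}.
\]
Given a fixed $\delta>0$, choose large constants $a_1,\dots,a_{J-1}$ in this order. We obtain $\|D\one_U\|\le\delta/2+o(1)$. So the assertion holds for each fixed $\delta$ when $V$ is large, and therefore also for some sequence $\delta\to0$.
\end{proof}

From now on, \emph{sparse} means $\delta$-sparse for this sequence $\delta$. By Lemma~\ref{lem-sparse},
\begin{equation}\label{notsparse}
\prob\big(|C^S(v)|\le\NV,\ C^S(v)\text{ is not sparse}\big)\le V^{-50}.
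\end{equation}
We let $K\to\infty$ so slowly that $K^2\vep\to0$, $K/\cn\to0$, and the error term in Lemma~\ref{lem-two} is $o(1/K)$. By \eqref{tri} and \eqref{pc},
\begin{equation}\label{par}
\vep\chi_0=\frac{1+o(1)}{K},\qquad\theta\chi_0=1+s\vep\chi_0+o(1/K),\qquad\theta+\nabla_{p_0}=o(1/K),\qquad\chi_0\to\infty.
\end{equation}

\subsection{One step of the exploration}\label{sec-step}

\begin{lemma}[Drift and variance]\label{lem-step}
Suppose that $Y_i\ge1$, and that $S$ and $U_i$ are sparse and have at most $\NV$ elements each. Let
\[
\Delta=\beta\vep^2(|U_{i+1}|-|U_i|)-\alpha\vep(Y_{i+1}-Y_i).
\]
Then, uniformly for $\alpha$ and $\beta$ in a bounded set,
\[
\E[e^\Delta\mid\mathcal F_i]=1+\vep^2\chi_0\Big(\beta-\alpha(s-\psi)+\frac{\alpha^2}{2}+o(1)\Big)
\]
for some $\psi$ with $0\le\psi\le|U_i\cup S|/(\vep V)$.
\end{lemma}

\begin{proof}
All expectations in this proof are conditional on $\mathcal F_i$. Let $U'=(U_i\cup S)\setminus\{y\}$. Realise $B$ in a fresh $p_0$-percolation on the whole graph, and let $\hat B\supseteq B$ be the full cluster of $y$. Flag each ordered pair of adjacent vertices independently with probability $q$. Realise $\xi$ as the number of $z\notin U'\cup B$ such that $(x,z)$ is flagged for some $x\in B$. Then $\xi\le\hat\xi$, where $\hat\xi$ is the number of flagged pairs starting in $\hat B$. Given $\hat B$, the law of $\hat\xi$ is $\Bi(\cn|\hat B|,q)$.

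\emph{First moments.} Put $\eta=\|D\tau_{p_0}\one_{U'}\|$. By Lemma~\ref{lem-two},
\[
\eta\le\chi_0|U_i\cup S|/V+o(1/K)=O(1/K).
\]
We have $\E\,e(B,U')\le\cn\eta$. Each vertex of $\hat B\setminus B$ is joined, outside $B$, to the outer end of an open edge from $B$ to $U'$. Conditioning on $B$ therefore gives
\[
\chi_0(1-p_0\cn\eta)\le\E|B|\le\chi_0.
\]
If $x,z\in\hat B$, then some vertex is joined to $y$, $x$ and $z$ by edge-disjoint open paths. So the BK inequality gives
\[
\E\,e(B,B)\le\cn\chi_0\,(\tau_{p_0}D\tau_{p_0})(y,y)\le\cn\chi_0\nabla_{p_0}.
\]
Since $1-(1-q)^r\ge rq(1-\theta)$ for $0\le r\le\cn$, we obtain from \eqref{par} that
\[
\theta\chi_0\ge\E\xi\ge q(1-\theta)\,\E\big[\cn|B|-e(B,U')-e(B,B)\big]\ge\theta\chi_0-\eta-o(1/K).
\]
Thus $\E(\hat\xi-\xi)=O(1/K)$, and $\E\xi-1=\vep\chi_0(s-\psi+o(1))$ with $\psi$ as in the statement. Hence
\[
\E\Delta=\vep^2\chi_0\big(\beta-\alpha(s-\psi)+o(1)\big).
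\]

\emph{Higher moments.} Let $R=1+\hat\xi+\theta|\hat B|$, so that $|\Delta|\le C\vep R$. Let $t=1/(24\chi_0)$. Then $3t\theta\le1/(4\chi_0^2)$, and \eqref{TG} gives
\[
\E e^{tR}\le e^t\,\E e^{3t\theta|\hat B|}=1+O(1/\chi_0).
\]
So $\E R^r\le Cr!\,24^r\chi_0^{r-1}$ for all $r\ge1$. As $\vep\chi_0\to0$, it follows that
\[
\sum_{r\ge3}\frac{\E|\Delta|^r}{r!}=O(\vep^3\chi_0^2)=o(\vep^2\chi_0).
\]

\emph{Second moments.} By \eqref{second}, $\E\hat\xi^2=\theta^2\E|\hat B|^2+O(1)=(1+o(1))\chi_0$. By the Cauchy--Schwarz inequality,
\[
\E(\hat\xi^2-\xi^2)\le2\,\E\big[(\hat\xi-\xi)^{1/2}\hat\xi^{3/2}\big]\le2\big(\E(\hat\xi-\xi)\,\E\hat\xi^3\big)^{1/2}=O(K^{-1/2}\chi_0).
\]
Also $\E(\Delta+\alpha\vep\xi)^2=O(\vep^2+\vep^4\chi_0^3)=o(\vep^2\chi_0)$. Therefore $\E\Delta^2=(\alpha^2+o(1))\vep^2\chi_0$. Expanding the exponential completes the proof.
\end{proof}

\subsection{Small clusters}

Let $S$ be small and sparse, possibly empty, and let $v\notin S$. Let $\mathcal S$ be the event that $C^S(v)$ is small and sparse, and put
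\[
\Phi(\beta)=\E\big[e^{\beta\vep^2|C^S(v)|};\mathcal S\big].
\]

\begin{lemma}[Generating function of small clusters]\label{lem-Phi}
For each fixed $\beta<1/2$,
\[
\Phi(\beta)\le1-\big(s+\sqrt{1-2\beta}+o(1)\big)\vep,
\]
with equality if $\beta\le0$.
\end{lemma}

\begin{proof}
Explore from $v$, and stop when $Y_i=0$ or when $U_i$ fails to be small and sparse. Until then, Lemma~\ref{lem-step} applies with $\psi=o(1)$. For fixed $\alpha$, the stopped process
\[
\exp\big(\beta\vep^2|U_i|-\alpha\vep Y_i\big)
\]
is thus a supermartingale if $(\alpha-s)^2<1-2\beta$, and a submartingale if $(\alpha-s)^2>1-2\beta$. Its initial value is $1-(\alpha+o(1))\vep$, and on $\mathcal S$ its final value is $e^{\beta\vep^2|C^S(v)|}$. Letting $\alpha$ increase to $s+\sqrt{1-2\beta}$ gives the upper bound.

Now let $\beta<0$ and $\alpha>s+\sqrt{1-2\beta}>0$, and put $u=1-\Phi(0)$. The process is at most $1$. If we stop at a large set, its final value is at most $e^{\beta\vep^2N}=o(1)$. The probability of stopping at a small set that is not sparse is at most $V^{-50}$. Hence
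\[
1-(\alpha+o(1))\vep\le\Phi(\beta)+o(u)+V^{-50}.
\]
Since $\Phi(\beta)\le1-u$, this shows first that $u=O(\vep)$, and then that $\Phi(\beta)\ge1-(\alpha+o(1))\vep$. This proves the lower bound for $\beta<0$. For $\beta=0$, use $\Phi(0)\ge\Phi(\beta)$ and let $\beta\uparrow0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-tail}]
Let $s=1$. By Lemma~\ref{lem-Phi} and convexity, for each fixed $\beta<1/2$,
\begin{equation}\label{convex}
\beta\,\Phi'(0)\le\Phi(\beta)-\Phi(0)\le\big(1-\sqrt{1-2\beta}+o(1)\big)\vep.
\end{equation}
Letting $\beta\to0$ from both sides gives $\Phi'(0)=(1+o(1))\vep$. Together with the value of $\Phi(0)$ and \eqref{notsparse}, this shows that, for all small sparse $S$ and all $v\notin S$,
\begin{equation}\label{env}
\prob(C^S(v)\text{ large})=(2+o(1))\vep,\qquad\E\big[|C^S(v)|;C^S(v)\text{ small}\big]=\frac{1+o(1)}{\vep}.
\end{equation}
Taking $S=\varnothing$ gives the first two assertions. For \eqref{tail}, choose $\beta'\in(\beta,1/2)$. Since $xe^{\beta x}\le C(e^{\beta'x}-1)$ for $x\ge0$, inequality \eqref{convex} at $\beta'$ gives
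\[
\E\big[|C(v)|e^{\beta\vep^2|C(v)|};\mathcal S\big]\le C/\vep.
\]
Now use \eqref{notsparse} again.
\end{proof}

\subsection{Large clusters}

In this subsection $s=1$ and $S=\varnothing$.

\begin{lemma}[No clusters of intermediate size]\label{lem-gap}
For $k\ge N$,
\[
\prob(k<|C(v)|\le\NV)\le3\vep e^{-\vep^2k/100}+V^{-50}.
\]
In particular, $\prob(N<|C(v)|\le\NV)=O(\vep L^{-10})$.
\end{lemma}

\begin{proof}
Explore from $v$, and stop when $Y_i=0$, when $|U_i|>\NV$, or when $U_i$ is not sparse. Let $\alpha=0.1$ and $\beta_i=0.085-0.1\,|U_i|/(\vep V)$. In Lemma~\ref{lem-step} we then have $\beta_i-\alpha(1-\psi)+\alpha^2/2\le-0.01$. So the stopped process
\[
\exp\Big(\vep^2\sum_{l<i}\beta_l\,(|U_{l+1}|-|U_l|)-\alpha\vep Y_i\Big)
\]
is a supermartingale, with initial value $e^{-\vep/10}$.

Suppose that $C(v)$ is sparse and has size $m\le\NV\le\frac32\vep V$. Since $\sum_l|U_l|(|U_{l+1}|-|U_l|)\le m^2/2$, the final exponent is at least
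\[
\vep^2\big(0.085(m-1)-0.075\,m\big)\ge\vep^2(m/100-1).
\]
Therefore
\[
\E\big[e^{\vep^2|C(v)|/100};\ |C(v)|\le\NV,\ C(v)\text{ sparse}\big]\le e^{\vep^2-\vep/10}\le1.
\]
Small clusters contribute at least $\Phi(0)\ge1-3\vep$ to the left side, so large ones contribute at most $3\vep$. Markov's inequality and \eqref{notsparse} finish the proof.
\end{proof}

In Case I, Lemma~\ref{lem-gap} leaves no room for two large clusters. In Case II it reaches only sizes polynomial in $\cn$, but then $\vep$ is large enough for sprinkling.

\begin{lemma}[Sprinkling]\label{lem-sprinkle}
In Case II, with probability at least $1-V^{-20}$, there is exactly one cluster with more than $k_*=\cn^{A_2/2}$ vertices, and it has at least $V^{9/10}$ vertices.
\end{lemma}

\begin{proof}
Let $p_1=p_c+\vep/(2\cn)$. The preceding lemmas hold for every admissible sequence $\vep$. They therefore hold uniformly for $p'\in[p_1,p]$, where Case II applies with the same $\NV$. Let $\mathcal L$ be the union of the $p_1$-clusters with more than $k_*$ vertices. Put $r=A_1+2J+4$. We fix $A_2$ so that
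\[
A_2/2\ge2r+6+(2r+1)(A_1+2),
\]
which also meets all our earlier requirements.

\emph{Step 1: every $p$-cluster with more than $k_*$ vertices meets $\mathcal L$.} Since $\vep^2k_*\ge\cn^3$, Lemma~\ref{lem-gap} gives $\prob_{p'}(k_*<|C(v)|\le2k_*)\le2V^{-50}$ for $p'\in[p_1,p]$. Cut $[p_1,p]$ into $V^{25}$ equal intervals. With probability $1-O(V^{-21})$, no interval contains two labels, and there is no cluster of size in $(k_*,2k_*]$ at any endpoint of an interval. There is then no such cluster for any $p'\in[p_1,p]$. Hence, as $p'$ increases, two clusters of size at most $k_*$ never merge into one of size greater than $k_*$. This proves the claim.

\emph{Step 2: every vertex is within distance $r$ of $\mathcal L$.} A ball of radius $r$ has at least $(\cn/r)^r$ vertices, and a ball of radius $2J$ has at most $\cn^{2J+1}$. So any ball of radius $r$ contains a set $W$ of $\cn^{A_1+2}$ vertices at mutual distances greater than $2J$. Explore from $W$ at parameter $p_1$, with the stopping rule of Lemma~\ref{lem-gap}. As $\NV\ll\vep V$, Lemma~\ref{lem-step} with $\alpha=1$ and $\beta=0$ shows that $e^{-\vep Y_i/2}$ is a supermartingale. Thus the clusters of $W$ have total size at most $\NV$ with probability at most
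\[
e^{-\vep|W|/2}+V^{-50}\le2V^{-50}.
\]
Otherwise one of them has more than $\NV/|W|\ge k_*$ vertices. A union bound over the balls proves the claim with probability $1-O(V^{-49})$. When it holds, $|\mathcal L|\ge V\cn^{-r-1}\ge V^{9/10}$.

\emph{Step 3: $\mathcal L$ lies in a single $p$-cluster.} Condition on the $p_1$-open edges, and assume the conclusion of Step 2. The other edges are independently $p$-open, each with probability at least $p-p_1\ge\cn^{-A_1-2}$. Divide the clusters in $\mathcal L$ into two non-empty classes, red and blue, and let $i$ be the number of clusters in the less numerous class. There are at most $V^i$ such divisions, up to exchanging the colours.

Give every vertex the colour of a nearest vertex of $\mathcal L$. Each colour is then used at least $ik_*$ times. The spectral gap of $D$ is $n/\cn$, so $e(Q,Q^c)\ge n|Q||Q^c|/V$ for every set $Q$. Hence at least $ik_*$ edges have ends of different colours. Each of them lies on a walk of length at most $2r+1$ from a red cluster to a blue one. Two such walks can meet only if the red ends of their edges are within distance $2r+2$. We can therefore select $ik_*\cn^{-2r-4}$ disjoint walks. The probability that none of them is $p$-open is at most
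\[
\exp\big(-ik_*\cn^{-2r-4-(2r+1)(A_1+2)}\big)\le e^{-i\cn^2}.
\]
Finally, $\sum_{i\ge1}V^ie^{-i\cn^2}\le V^{-50}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-unique}]
By Lemma~\ref{lem-gap}, the expected number of clusters of size in $(N,\NV]$ is $O(V\vep L^{-10}/N)=O(L^{-9})$. In Case I, if there are two large clusters and $Z\le3\vep V=2\NV$, then one of them has its size in this range. In Case II, if there are two large clusters, then either one of them has its size in this range or the event in Lemma~\ref{lem-sprinkle} fails.
\end{proof}

\subsection{A lower bound on the cluster tail}

\begin{lemma}[Lower bound on the tail]\label{lem-lower}
Let $s=\pm1$, fix $\gamma>0$, and let $k=2\gamma\vep^{-2}\log L$. Then
\[
\prob_p(k\le|C(v)|\le2k)\ge\vep L^{-\gamma-o(1)}.
\]
\end{lemma}

\begin{proof}
First apply Lemma~\ref{lem-Phi} with $s=-1$ and $S=\varnothing$. For $\beta\le0$, the convex functions $(\Phi(\beta)-1)/\vep$ converge to $1-\sqrt{1-2\beta}$. So their derivatives converge for $\beta<0$, that is,
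\[
\vep\,\E\big[|C(v)|e^{\beta\vep^2|C(v)|};\mathcal S\big]\to(1-2\beta)^{-1/2}.
\]
The limit is the Laplace transform of the square of a standard normal variable, which has a positive density on $(0,\infty)$. By the continuity theorem, for each fixed $\eta\in(0,1)$ there is $c>0$ such that
\begin{equation}\label{window}
\prob_{p_c-\vep/\cn}\big(\vep^{-2}\le|C(v)|\le(1+\eta)\vep^{-2}\big)\ge c\vep.
\end{equation}

This holds for every admissible sequence. We apply it to $\vep'=k^{-1/2}$, which satisfies $V^{-1/3}\ll\vep'\ll\vep$. With $p'=p_c-\vep'/\cn$ and $\mathcal E=\{k\le|C(v)|\le(1+\eta)k\}$, we get $\prob_{p'}(\mathcal E)\ge c\vep'$.

Let $T$ and $X$ be as in Lemma~\ref{lem-score}, for $W=\{v\}$ and the parameter $p'$. The event $\mathcal E$ is determined by the edges touching $C(v)$. Hence $\prob_p(\mathcal E)=\E_{p'}[e^{aX-bT};\mathcal E]$, where
\[
a=\log\frac{p(1-p')}{p'(1-p)}=O(\vep),\qquad
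b=p'\log\frac{p'}{p}+(1-p')\log\frac{1-p'}{1-p}=(1+o(1))\frac{\vep^2}{2\cn}.
\]
On $\mathcal E$ we have $T\le(1+\eta)k\cn$. Also,
\[
\E_{p'}[X^2\mid\mathcal E]\le\frac{p'\cn\chi(p')}{c\vep'}=O(k).
\]
By Jensen's inequality,
\[
\prob_p(\mathcal E)\ge c\vep'\exp\Big(-O(\vep\sqrt k)-(1+\eta+o(1))\frac{\vep^2k}{2}\Big)=\vep L^{-(1+\eta)\gamma-o(1)}.
\]
Since $\eta$ is arbitrary, the lemma follows.
\end{proof}

\section{Fluctuations of the number of vertices in large clusters}\label{S-conc}

Mark each vertex independently with probability $1-e^{-h}$, where
\[
h=\vep^2L^{-3/4}\quad\text{if }s=1,\qquad h=0\quad\text{if }s=-1.
\]
Call a cluster \emph{marked} if it contains a marked vertex, and \emph{unmarked} otherwise. Let $M$ be the probability that $C(v)$ is marked, and let $Z^*$ be the number of vertices in marked clusters. For $s=1$, the variable $Z^*$ is close to $Z$, and Lemma~\ref{lem-score} applies to it. We use repeatedly that, given $C(x)=S$, the cluster of a vertex $y\notin S$ is distributed as $C^S(y)$, with independent marks.

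\subsection{Key ingredients}

In this subsection $s=1$. Both $h\vep V$ and $hV^{9/10}$ are at least $L^{1/8}$. So Lemma~\ref{lem-gap}, together with Lemma~\ref{lem-sprinkle} in Case II, gives $\E[e^{-h|C(v)|/2};C(v)\text{ large}]=O(\vep L^{-10})$. Consequently,
\begin{equation}\label{lu}
\begin{split}
\prob(C(v)\text{ large and unmarked})&=O(\vep L^{-10}),\\
\E[|C(v)|;C(v)\text{ large and unmarked}]&=O(\vep^{-1}L^{-9}).
\end{split}
\end{equation}
By Proposition~\ref{prop-tail}, the probability that $C(v)$ is small and marked is $O(h/\vep)=o(\vep)$. Hence
\begin{equation}\label{M}
M=(2+o(1))\vep.
\end{equation}
Summing \eqref{tail} over $k\le N$ gives
\begin{equation}\label{small2}
\E[|C(v)|^2;C(v)\text{ small}]=O(\vep^{-3}).
\end{equation}
Since $xe^{-hx}\le\min(x,1/h)$, for an arbitrary set $S$ and $y\notin S$ we have
\begin{equation}\label{anyS}
\E[|C^S(y)|;C^S(y)\text{ unmarked}]\le\E\min(|C(y)|,1/h)=O(\vep^{-1}L^{3/4}).
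\end{equation}

We also need two estimates for pairs of clusters. Conditioning on $C(x)$, and using \eqref{notsparse} and \eqref{env}, gives
\begin{multline}\label{pair1}
\E\big[|C(x)||C(y)|;\ x\nc y,\ \text{both small},\ |C(x)|\ge k\big]\\
\le(1+o(1))\,\vep^{-1}\,\E[|C(x)|;k\le|C(x)|\le N]+V^{-48}.
\end{multline}
Conditioning on a large cluster, and using \eqref{lu} and \eqref{anyS}, gives
\begin{equation}\label{pair2}
\E\big[|C(x)||C(y)|;\ x\nc y,\ \text{both unmarked, not both small}\big]=O(\vep^{-2}L^{-8}).
\end{equation}

\subsection{Variance estimates}

Let $Q_k$ be the number of vertices in unmarked clusters of size at least $k$, and let $\pi_k=\E Q_k/V$. Sums over $x\sim y$ are over ordered pairs.

\begin{lemma}[Variance of the number of vertices in unmarked clusters]\label{lem-var}
For $s=\pm1$ and $k\ge1$,
\begin{multline*}
\var Q_k\le V(1-\pi_k)\,\E\big[|C(v)|;\ C(v)\text{ unmarked},\ |C(v)|\ge k\big]\\
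+pM\sum_{x\sim y}\E\big[|C(x)||C(y)|;\ x\nc y,\ \text{both unmarked and of size at least }k\big].
\end{multline*}
\end{lemma}

\begin{proof}
For $y\notin S$, let $\mathcal A^S(y)$ be the event that $C^S(y)$ is unmarked and has size at least $k$. Then
\[
\E Q_k^2=\sum_x\ \sum_{S:\,|S|\ge k}\prob(C(x)=S)\,e^{-h|S|}\Big(|S|+\sum_{y\notin S}\prob(\mathcal A^S(y))\Big).
\]
Suppose that $\mathcal A^S(y)$ occurs but $C(y)$ is marked. Then some open edge leads from $C^S(y)$ to a vertex of $S$ that is joined to a marked vertex outside $C^S(y)$. Given $C^S(y)$ and its marks, this has probability at most $pM\,e(C^S(y),S)$. Therefore
\[
\prob(\mathcal A^S(y))\le\pi_k+pM\,\E\big[e(C^S(y),S);\mathcal A^S(y)\big].
\]
Substitute this above, and note that $|S|+(V-|S|)\pi_k=V\pi_k+(1-\pi_k)|S|$. The term $V\pi_k$ produces $(\E Q_k)^2$, and the term $(1-\pi_k)|S|$ produces the first term in the lemma. What remains is $pM$ times the expected sum of $|\mathcal C||\mathcal C'|\,e(\mathcal C,\mathcal C')$ over ordered pairs of distinct unmarked clusters $\mathcal C,\mathcal C'$ of size at least $k$. This is the second term.
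\end{proof}

\begin{lemma}[Variance and derivative]\label{lem-deriv}
Let $s=1$. With the derivative taken at fixed $h$,
\[
\var Z^*\le(2+o(1))\frac V\vep,\qquad(1-p)\frac{d}{dp}\E Z^*\ge(2-o(1))\cn V.
\]
\end{lemma}

\begin{proof}
We have $Z^*=V-Q_1$ and $1-\pi_1=M$. For $k=1$, the first term in Lemma~\ref{lem-var} is $O(V)$, by Proposition~\ref{prop-tail}, \eqref{lu} and \eqref{M}. By \eqref{pair1} and \eqref{pair2}, the second term is at most $(1+o(1))p\cn VM\vep^{-2}=(2+o(1))V/\vep$.

By Russo's formula,
\[
(1-p)\frac{d}{dp}\E Z^*=\sum_{x\sim y}\E\big[|C(x)|;\ C(x)\text{ unmarked},\ C(y)\text{ marked}\big].
\]
If $C(x)$ is small and sparse, then at least $(1-\delta)\cn$ neighbours $y$ of $x$ lie outside it. By \eqref{env}, each of them has a large cluster with conditional probability $(2+o(1))\vep$. Moreover, Proposition~\ref{prop-tail}, \eqref{notsparse} and \eqref{small2} give
\[
\E\big[|C(x)|e^{-h|C(x)|};\ C(x)\text{ small and sparse}\big]=(1+o(1))/\vep.
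\]
Hence
\[
\sum_{x\sim y}\E\big[|C(x)|;\ C(x)\text{ small and unmarked},\ C(y)\text{ large}\big]\ge(2-o(1))\cn V.
\]
By \eqref{lu} and \eqref{anyS}, the configurations in which $C(y)$ is unmarked contribute only $O(L^{-9})$ to each summand. This proves the second bound.
\end{proof}

\subsection{Proofs of Propositions \ref{prop-bin} and \ref{prop-many}}

\begin{proof}[Proof of Proposition \ref{prop-bin}]
Apply Lemma~\ref{lem-score} with $W$ the set of marked vertices, so that $|\mathcal Z|=Z^*$. By \eqref{M} and Lemma~\ref{lem-deriv},
\[
\var Z^*\le(2+o(1))V/\vep,\qquad\E[XZ^*]\ge(2-o(1))V,\qquad\E X^2\le(2+o(1))\vep V.
\]
Expanding the square, we find that
\begin{equation}\label{linear}
\E\big[(Z^*-\E Z^*-X/\vep)^2\big]\le\big(2-4+2+o(1)\big)V/\vep=o(V/\vep).
\end{equation}

Next we replace $X$ by a sum with a fixed number of terms. By the Cauchy--Schwarz inequality, the first two bounds above give $\E X^2\ge(2-o(1))\vep V$. Thus $\E T\ge(2-o(1))\vep\cn V$. On the other hand, $T\le\cn Z^*$ and $\E|Z^*-2\vep V|=o(\vep V)$. Hence $\E|T-T_0|=o(\vep\cn V)$, where $T_0=\lfloor2\vep\cn V\rfloor$. Put $\Xi=\sum_{i\le T_0}\omega_i$, with $(\omega_i)$ as in the proof of Lemma~\ref{lem-score}. Since $T$ is a stopping time,
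\begin{equation}\label{wald}
\E\big[(X-(\Xi-\E\Xi))^2\big]=p(1-p)\,\E|T-T_0|=o(\vep V).
\end{equation}

Finally, write $Z^*-Z=R_1-R_2$. Here $R_1$ counts the vertices in small marked clusters, and $R_2$ counts those in large unmarked clusters. Split each second moment according to whether or not the two vertices lie in the same cluster. By \eqref{small2} and \eqref{pair1},
\[
\E R_1^2=O\big(hV\vep^{-3}+h^2V^2\vep^{-2}\big)=O\big(L^{-1/2}V/\vep\big).
\]
By \eqref{lu}, and since $\prob(C^S(y)\text{ large})\le\prob(C(y)\text{ large})=O(\vep)$,
\[
\E R_2^2=O\big(V\vep^{-1}L^{-9}+V^2\vep^2L^{-10}\big)=O\big(L^{-9}V/\vep\big).
\]
So $\var(Z^*-Z)=o(V/\vep)$. Together with \eqref{linear} and \eqref{wald}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-many}]
Let $k=2\gamma\vep^{-2}\log L$. Since $hk\to0$, Lemma~\ref{lem-lower} gives
\[
\E Q_k\ge\vep VL^{-\gamma-o(1)}=\vep^{-2}L^{1-\gamma-o(1)}.
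\]
By Lemma~\ref{lem-var},
\[
\var Q_k\le V\vep^{-1}L^{-\gamma+o(1)}.
\]
Indeed, for $s=1$ this follows from \eqref{tail}, with $\beta$ arbitrarily close to $1/2$, and from \eqref{lu}, \eqref{M}, \eqref{pair1} and \eqref{pair2}. For $s=-1$ we have $M=0$, and it follows from \eqref{subtail}. Thus
\[
\frac{\var Q_k}{(\E Q_k)^2}\le L^{\gamma-1+o(1)}\to0,
\]
and \whp{} $Q_k\ge\frac12\E Q_k$.

The expected number of vertices in large unmarked clusters is $O(\vep VL^{-10})=o(\vep^{-2})$, by \eqref{lu} if $s=1$ and by \eqref{subtail} if $s=-1$. So, \whp{}, at least $\vep^{-2}L^{(1-\gamma)/2}$ of the vertices counted by $Q_k$ lie in small clusters. This completes the proof of the proposition, and of Theorems~\ref{thm-main} and~\ref{thm-sub}.
\end{proof}

\end{document}
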